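\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\widetilde{w}}

\title{A sharp Shearer bound for $K_r$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shearer's bound on the independence number of triangle-free graphs is known to be optimal only up to a factor of $2$. We solve the corresponding problem for $K_r$-free graphs, including the leading constant, whenever $r$ is superpolylogarithmic and subpolynomial in the degree. In this range, every $n$-vertex $K_r$-free graph of average degree $d$ has an independent set of size $(1-o(1))\frac{n}{d}\cdot\frac{\ln d}{\ln r}$, and every $K_r$-free graph of maximum degree $\Delta$ has fractional chromatic number at most $(1+o(1))\Delta\frac{\ln r}{\ln \Delta}$. Both bounds are asymptotically best possible. Earlier bounds gained only the square root of the correct factor over the greedy bound. We also determine asymptotically the largest chromatic number of a $K_r$-free graph with $m$ edges in the analogous range.

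These results come from a technical theorem on the hard-core model. Its proof uses the Motzkin--Straus inequality to trade the independence constraint for a penalty of about $1/r$ per edge.
\end{abstract}

\maketitle

\section{Introduction}

By Tur\'an's theorem, a graph $G$ with $n$ vertices and average degree $d$ has independence number $\alpha(G)\ge n/(d+1)$, and disjoint unions of cliques show that this is tight. How much can be gained by forbidding cliques is a basic question of Ramsey theory. For triangle-free graphs, Shearer~\cite{shearer83} proved in 1983 that $\alpha(G)\ge(1-o(1))\frac{\ln d}{d}n$. Random graphs show that the constant $1$ cannot be raised beyond $2$, and it is not known where in between the truth lies. The same factor of $2$ separates the best bounds on the Ramsey number $R(3,k)$, see~\cite{hhkp}.

There is a parallel story for coloring. Recall that the \emph{fractional chromatic number} $\chi_f(G)$ is the least $k$ for which some random independent set contains each vertex with probability at least $1/k$, so that $n/\alpha(G)\le\chi_f(G)\le\chi(G)$. Sharpening a theorem of Johansson, Molloy~\cite{molloy} showed that triangle-free graphs of maximum degree $\Delta$ satisfy $\chi(G)\le(1+o(1))\frac{\Delta}{\ln\Delta}$. Martinsson and Steiner~\cite{MS}, confirming a conjecture of Kelly and Postle~\cite{KP}, found a fractional coloring in which each vertex receives the probability that Shearer's bound predicts from its own degree. These bounds, too, are only known to be tight up to a factor of $2$.

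For $K_r$-free graphs, Ajtai, Erd\H{o}s, Koml\'os and Szemer\'edi~\cite{aeks} conjectured that a logarithmic gain persists for every fixed $r$. Shearer~\cite{shearer95} proved this up to a factor of $\ln\ln d$, and the conjecture and its coloring version were recently proved by OpenAI~\cite{oai1,oai2}. The best dependence on $r$ obtained from this method is $\alpha(G)=\Omega\big(\frac nd\cdot\frac{\ln d}{r}\big)$. This is due to Kang and was extended to local demands by Davies, Dhawan, Methuku, Nguyen and Seo, see~\cite{ddmns}. It gives no gain once $r\ge\ln d$. For such $r$ the best known bound is
$$\alpha(G)=\Omega\left(\frac nd\sqrt{\frac{\ln d}{\ln r}}\right),$$
proved by Bansal, Gupta and Guruganesh~\cite{bgg} and extended to colorings by Bonamy, Kelly, Nelson and Postle~\cite{bknp}.

In the other direction, one can replace the cliques in Tur\'an's example by Ramsey graphs. Suppose that $\ln\ln d\ll\ln r\ll\ln d$, where $x\ll y$ means $x=o(y)$. By the Erd\H{o}s--Szekeres bound~\cite{es}, a $K_r$-free graph on $d+1$ vertices has an independent set of size at least $\frac{\ln d}{\ln r}$. In $K_r$-free binomial random graphs the independence number is about twice that, but a recent construction of Brada\v{c}~\cite{bradac} attains $(1+o(1))\frac{\ln d}{\ln r}$.

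\medskip

\paragraph*{\textbf{Our results.}} We show that in this range nothing is asymptotically worse than a disjoint union of Ramsey graphs: the Erd\H{o}s--Szekeres gain multiplies Tur\'an's bound with no loss. Our first two theorems hold for all $r\ge3$.

\begin{theorem}\label{thm:frac}
There is an absolute constant $C$ such that for every $\Delta\ge3$, every $K_r$-free graph $G$ of maximum degree at most $\Delta$ satisfies
$$\chi_f(G)\le\left(\sqrt{\ln r}+C\sqrt{\ln\ln\Delta}\right)^2\frac{\Delta}{\ln\Delta}.$$
\end{theorem}

\begin{theorem}\label{thm:ind}
Every $n$-vertex $K_r$-free graph $G$ of average degree at most $d$ satisfies
$$\alpha(G)\ge(1-o(1))\,\frac nd\cdot\frac{\ln d}{\ln r+100\ln\ln d},$$
where the $o(1)$ term tends to $0$ as $d\to\infty$, uniformly in $r$.
\end{theorem}

These improve the order of magnitude of the earlier bounds whenever $r\gg\ln\ln d$ and $\ln r\ll\ln d$. Once $r$ is superpolylogarithmic, they are sharp.

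\begin{theorem}\label{thm:sharp}
Let $d\to\infty$ and $\ln\ln d\ll\ln r\ll\ln d$. The minimum of $\alpha(G)/|V(G)|$ over $K_r$-free graphs of average degree at most $d$ is
$$(1+o(1))\frac{\ln d}{d\ln r},$$
and the maximum of $\chi_f(G)$ over $K_r$-free graphs of maximum degree at most $d$ is $(1+o(1))\frac{d\ln r}{\ln d}$.
\end{theorem}

So in this range the factor-$2$ question has an answer: the smaller constant is the right one, and random graphs are not extremal. We know of no earlier range of $d$ and $r$ in which the gain over Tur\'an's bound is unbounded and its leading constant has been determined.

Theorem~\ref{thm:frac} also yields sharp bounds on the ordinary chromatic number.

\begin{theorem}\label{thm:edges}
Let $m\to\infty$ and $\ln\ln m\ll\ln r\ll\ln m$. The maximum chromatic number of a $K_r$-free graph with at most $m$ edges is
$$(2\sqrt2+o(1))\frac{\sqrt m\,\ln r}{\ln m}.$$
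\end{theorem}

\begin{theorem}\label{thm:chi}
Let $\Delta\to\infty$, $\ln r\gg\ln\ln\Delta$ and $\ln n\le\Delta^{o(1)}$. Every $n$-vertex $K_r$-free graph $G$ of maximum degree at most $\Delta$ satisfies $\chi(G)\le(1+o(1))\frac{\Delta\ln r}{\ln\Delta}$.
\end{theorem}

Our results do not narrow the gap for triangle-free graphs, and for fixed $r$ they are weaker than those of~\cite{oai1,oai2} by a factor of order $\ln\ln d$. We expect that the restriction on $n$ in Theorem~\ref{thm:chi} can be dropped and that $r\to\infty$ is the only assumption needed.

\begin{conjecture}
As $r,\Delta\to\infty$, every $K_r$-free graph $G$ of maximum degree at most $\Delta$ satisfies $\chi(G)\le(1+o(1))\frac{\Delta\ln r}{\ln\Delta}$.
\end{conjecture}

The proof works with the hard-core model, which Davies, Jenssen, Perkins and Roberts~\cite{djpr} used for triangle-free graphs. Suppose that a typical vertex has noticeably fewer than $\frac{\ln\Delta}{\ln r}$ neighbors in a sample $X$ from this model. We show that the partition function then grows too fast with the fugacity. To do so, we delete a tiny fraction of $X$ and insert a much larger number of new vertices. An edge between $u\in X$ and a candidate $x$ is handled in one of two ways. If $u$ and $x$ have few candidates as common neighbors, then $x$ may be used only if $u$ is deleted, and one deletion serves many insertions. Otherwise we tolerate the edge at the price of a factor of about $1/r$. A comparison inequality (Lemma~\ref{lem:soft}) shows that this is legitimate, and it is the only place where $K_r$-freeness enters the key argument.

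Several tools are borrowed. Random reweightings of mean one go back to Johansson, and controlling triangles under reweighting is central to~\cite{oai1,ddmns}. Comparing partition functions by differentiating along a path of interactions is a standard method in statistical physics, see~\cite{gt}. The proof of Theorem~\ref{thm:frac} uses Baker's shifting technique~\cite{baker}, and that of Theorem~\ref{thm:ind} passes to a subgraph of bounded degree in the spirit of Caro and Hansberg~\cite{ch}.

\medskip

\paragraph*{\textbf{Organization.}} Section~\ref{sec:key} contains the key technical result, Theorem~\ref{thm:key}. The theorems above are deduced from it in Section~\ref{sec:deduce}.

\section{Key technical result}\label{sec:key}

We write $N(v)$ and $N[v]$ for open and closed neighborhoods, $\one_S$ for the indicator function of a set $S$, and $a(S):=\sum_{v\in S}a(v)$ for a function $a$ on the vertices. We denote Shannon entropy by $H$ and the binary entropy function by $h$, both with natural logarithms. Recall that $h(x)\le x\ln(e/x)$.

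\begin{theorem}\label{thm:key}
Let $r\ge3$, let $\Delta\ge2$ and $T\ge\max\{100,\ln\Delta\}$ be real numbers, and put
$$p:=\frac{\ln\Delta}{\Delta(\ln r+100\ln T)}.$$
Every $n$-vertex $K_r$-free graph $G$ of maximum degree at most $\Delta$ has a random independent set $I$ such that $\PP[v\in I]\le p$ for every vertex $v$, with equality for all but at most $n/T$ vertices.
\end{theorem}

Fix $G=(V,E)$, $r$, $\Delta$, $T$ and $p$ as in the theorem. If $p<\frac1{2\Delta}$, then a random subset of a random color class of a greedy coloring will do. So we assume from now on that $\frac12\le p\Delta\le T$. We use the constants
$$\sigma:=T^{-2},\qquad\delta:=T^{-6},\qquad\tau:=T^{-16},\qquad\gamma:=T^{-57},\qquad D:=T^8,\qquad M:=T^{13}.$$

For $\lambda:V\to\mathbb R_{\ge0}$, let $Z(\lambda):=\sum_I\prod_{v\in I}\lambda(v)$, where $I$ runs over the independent sets of $G$. The \emph{hard-core model} with fugacities $\lambda$ picks $I$ with probability proportional to its term in this sum. We also need a version with general pair interactions and repeated vertices. For $\mu:V\to\mathbb R_{\ge0}$ and a symmetric function $f$ on $V\times V$ that takes values in $[0,1]$ on the support of $\mu$, let
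$$\Xi(\mu,f):=\sum_{k\ge0}\frac1{k!}\sum_{v_1,\dots,v_k\in V}\ \prod_i\mu(v_i)\prod_{i<j}f(v_i,v_j).$$
This is at least $1$ and is non-decreasing in $\mu$. Keeping only the terms of degree at most one in $\nu\ge0$ gives
\begin{equation}\label{eq:split}
\Xi(\mu+\nu\one_{\{u\}},f)\ge\Xi(\mu,f)+\nu\,\Xi(\mu\cdot f(u,\cdot),f).
\end{equation}
For $a:V\to\mathbb R_{\ge0}$, define
$$f_a(u,v):=\begin{cases}\frac{\gamma}{r}\,a(N[u]\cap N[v])&\text{if }uv\in E,\\[2pt]1-\gamma\left(1-\frac1r\right)a(N[u]\cap N[v])&\text{otherwise (including $u=v$).}\end{cases}$$
For $a\equiv0$ we obtain the indicator $f_0$ of non-adjacency, and $\Xi(\mu,f_0)=Z(e^\mu-1)$. Increasing $a$ permits edges and slightly penalizes nearby non-edges. In a $K_r$-free graph, this trade never increases the partition function.

\begin{lemma}\label{lem:soft}
If $0\le a\le b$ and $\gamma\,b(N[v])\le1$ for all $v$ in the support of $\mu$, then $\Xi(\mu,f_b)\le\Xi(\mu,f_a)$.
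\end{lemma}

\begin{proof}
For $t\in[0,1]$, the function $f^t:=(1-t)f_a+tf_b$ takes values in $[0,1]$ on the support of $\mu$. Differentiating term by term gives
$$\frac{d}{dt}\Xi(\mu,f^t)=\frac12\sum_{k\ge0}\frac1{k!}\sum_{v_1,\dots,v_k}\prod_i\mu(v_i)\prod_{i<j}f^t(v_i,v_j)\sum_{x,y\in V}g(x)g(y)(f_b-f_a)(x,y),$$
where $g(x):=\mu(x)\prod_if^t(v_i,x)\ge0$. The innermost sum equals
$$\gamma\sum_{z\in V}(b-a)(z)\left(\frac{g(N[z])^2}{r}-\sum_{x,y\in N[z]}f_0(x,y)g(x)g(y)\right).$$
The Motzkin--Straus inequality~\cite{motzkin} states that in a graph with clique number at most $r$, every non-negative $g$ and every vertex set $S$ satisfy $\sum_{x,y\in S}f_0(x,y)g(x)g(y)\ge g(S)^2/r$. So the derivative is non-positive.
\end{proof}

The next lemma bounds $\Xi$ from below by means of a greedy process.

\begin{lemma}\label{lem:greedy}
Let $w:V\to[0,1]$ have support contained in that of $\mu$. There is a random set $Y\subseteq V$ with $\PP[x\in Y]\le w(x)$ for all $x$ such that
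$$\E|Y|\ge w(V)-\sum_{x,y}w(x)w(y)(1-f(x,y))\qquad\text{and}\qquad\ln\Xi(\mu,f)\ge\E\sum_{x\in Y}\ln\frac{\mu(x)}{w(x)}.$$
\end{lemma}

\begin{proof}
Go through the support of $w$ in any order, and add $x$ to $Y$ with probability $w(x)\prod_yf(y,x)$, where $y$ runs over the vertices added so far. The product is at least $1-\sum_y(1-f(y,x))$, which gives the bound on $\E|Y|$. For each set $S$ we have $\PP[Y=S]\le\prod_{x\in S}w(x)\prod_{\{x,y\}\subseteq S}f(x,y)$. Hence $\Xi(\mu,f)\ge\E\prod_{x\in Y}\frac{\mu(x)}{w(x)}$, and Jensen's inequality completes the proof.
\end{proof}

The main step is the following. It says that any random independent set with marginals at most $p$ can be enlarged with a gain in entropy.

\begin{proposition}\label{prop:augment}
Let $X$ be a random independent set with $\PP[v\in X]\le p$ for all $v$. Let $\lambda:V\to(0,1]$, and let $B\subseteq V$ with $|B|\ge n/T$. Then
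$$\ln\Xi(\lambda+\delta^2\one_B,f_0)\ge H(X)+\E\sum_{v\in X}\ln\lambda(v)+\frac{n}{4T^3\Delta}.$$
\end{proposition}

\begin{proof}
Put $w_*:=\frac{\sigma}{\Delta+1}$ and $W:=w_*|B|$, so that $W\ge\frac{n}{2T^3\Delta}$. Since $\frac\delta\Delta\le2\delta p$ and $\ln\frac{e\Delta}{\delta}\le2T$, we have
\begin{equation}\label{eq:entropy}
n\,h(2\delta p)\le4\delta Tpn\le8W/T.
\end{equation}
Write $d_X(x):=|X\cap N(x)|$. We first discard the vertices for which this is large. Choose a subset $X_0\subseteq X$ by taking each element independently with probability $\delta$ and then, for each $x$ with $d_X(x)>D$ that has no chosen neighbor, adding one of its neighbors in $X$. Then $\E|X_0|\le\delta pn+ne^{-\delta D}\le2\delta pn$.

Let $w_0(x):=w_*$ if $x\in B$ has no neighbor in $X_0$, and $w_0(x):=0$ otherwise. Then $w_0(N[v])\le\sigma$ for all $v$, and $|X\cap N[x]|\le D$ whenever $w_0(x)>0$. Moreover, $w_0(V)\le W$ and
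\begin{equation}\label{eq:initial}
\E w_0(V)\ge w_*(|B|-2\delta pn\Delta)\ge(1-2T^{-4})W.
\end{equation}

\medskip
\noindent\textbf{The process.} Enumerate $V=\{u_1,\dots,u_n\}$. Let $\xi_1,\dots,\xi_n$ be independent of each other and of $(X,X_0)$, each equal to $1/\delta$ with probability $\delta$ and to $0$ otherwise. We define weights $w_i$ on the candidates for insertion, their running maxima $a_i$, and sets $U_i$ of usable vertices. Start with $a_0:=w_0$ and $U_0:=V$. Call step $i$ \emph{active} if $u_i\in X\cap U_{i-1}$, and let
$$L_i:=\{x\in N(u_i):w_{i-1}(N[u_i]\cap N[x])\le\tau\}$$
if step $i$ is active, and $L_i:=\emptyset$ otherwise. Obtain $\tw_i$ from $w_{i-1}$ by multiplying the weights on $L_i$ by $\xi_i$, and set
$$a_i:=\max\{a_{i-1},\tw_i\},\qquad U_i:=\{v:a_i(N[v])\le M\},\qquad w_i:=\tw_i\one_{U_i}.$$
The part of $X$ that we keep is $X':=\{u_i:\text{step $i$ is active and }\xi_i=0\}$.

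Note that the sets $U_i$ decrease, that $w_i\le a_i$, and that $w_i$ and $a_i$ vanish wherever $w_0$ does. Also $w_i\le1$, because a weight is multiplied only when it is at most $\tau$.

\begin{claim}\label{cl:weights}
Conditionally on $X$ and $X_0$, the following hold for all $x\in V$ and $1\le i\le n$.
\begin{enumerate}
\item[(a)] $\E\tw_i(x)\le w_0(x)$ and $\E a_n(x)\le(D+1)w_0(x)$.
\item[(b)] $\E[\tw_i(x)\tw_i(N[x])]\le2\sigma w_0(x)$.
\item[(c)] $\E w_n(V)\ge(1-3T^{-7})w_0(V)$.
\item[(d)] $\gamma\,\E\sum_za_n(z)w_n(N[z])^2\le\sigma w_0(V)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\E_i$ denote expectation conditioned also on $\xi_1,\dots,\xi_i$. We have $\E_{i-1}\tw_i=w_{i-1}$ and $w_i\le\tw_i$, so each $w_i(x)$ is a supermartingale. Let $J(x):=\{i:u_i\in X\cap N(x)\}$. We can have $x\in L_i$ only if $i\in J(x)$, and $|J(x)|\le D$ if $w_0(x)>0$. Now (a) follows from $a_n(x)\le w_0(x)+\sum_{i\in J(x)}\tw_i(x)$.

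For (b), if $x\notin L_i$ then $\E_{i-1}[\tw_i(x)\tw_i(N[x])]=w_{i-1}(x)w_{i-1}(N[x])$. If $x\in L_i$, then the left-hand side exceeds the right-hand side by at most
$$\delta^{-1}w_{i-1}(x)\,w_{i-1}(L_i\cap N[x])\le\frac\tau\delta\,w_{i-1}(x).$$
Summing over the steps gives the bound $(\sigma+D\tau/\delta)w_0(x)=2\sigma w_0(x)$.

For (c), let $\Psi_i:=\sum_xw_i(x)a_i(N[x])$. Vertices outside $U_i$ satisfy $a_i(N[x])>M$, and $a_i-a_{i-1}\le\tw_i\one_{L_i}$. Therefore
$$\Psi_i+M(\tw_i(V)-w_i(V))\le\sum_x\tw_i(x)a_i(N[x])\le\sum_x\tw_i(x)a_{i-1}(N[x])+\sum_{z\in L_i}\tw_i(z)\tw_i(N[z]).$$
The first sum on the right has expectation $\E\Psi_{i-1}$. Taking expectations, summing over $i$ and using (b), we obtain
$$M(w_0(V)-\E w_n(V))\le\Psi_0+2D\sigma w_0(V)\le3D\sigma w_0(V).$$
As $D\sigma/M=T^{-7}$, this is (c).

For (d), fix $z$ and let $S_i:=w_i(N[z])$. In an active step $j$ we have $u_j\in U_{j-1}$, so $w_{j-1}(L_j)\le M$. Hence, in every step,
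$$\E_{j-1}S_j^2\le S_{j-1}^2+\delta^{-1}w_{j-1}(L_j\cap N[z])^2\le S_{j-1}^2+\frac M\delta\sum_{x\in N[z]:\,j\in J(x)}w_{j-1}(x).$$
Summing over $j>i$ gives $\E_iS_n^2\le S_i^2+\frac{DM}{\delta}S_i$. If $a_i(z)>a_{i-1}(z)$, then $w_{i-1}(z)>0$, so $z\in U_{i-1}$ and $S_i\le M/\delta$. Also $S_0\le M/\delta$. Writing $a_n(z)$ as $a_0(z)$ plus its increments and using (a), we get
$$\E[a_n(z)S_n^2]\le2D(M/\delta)^2\,\E a_n(z)\le3T^{54}w_0(z).$$
Since $3T^{54}\gamma\le\sigma$, this proves (d).
\end{proof}

\noindent\textbf{Following the partition function.} For $0\le i\le n$ define
$$\mu_i(x):=\one_{U_i}(x)\left(\lambda(x)\one_{\{u_{i+1},\dots,u_n\}}(x)+\delta^2\one_B(x)\right)\prod_{j\le i:\,u_j\in X'}f_{a_{j-1}}(u_j,x)$$
and $\Xi_i:=\Xi(\mu_i,f_{a_i})$. As $\gamma M\le\frac12$, we have $f_{a_i}(u,\cdot)\in[0,1]$ for every $u\in U_i$, so this makes sense. By Lemma~\ref{lem:soft}, $\Xi_0\le\Xi(\lambda+\delta^2\one_B,f_0)$. Since $1-21/T\ge\frac12$, the proposition follows by adding the next two claims.

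\begin{claim}\label{cl:old}
$\E\ln\Xi_0\ge H(X)+\E\sum_{v\in X}\ln\lambda(v)+\E\ln\Xi_n-17W/T$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\mathcal F_i$ be generated by $X_0$, $X\cap\{u_1,\dots,u_i\}$ and $\xi_1,\dots,\xi_i$. This determines the first $i$ steps of the process. Write $\mu_{i-1}=\mu^-+\nu_i\one_{\{u_i\}}$, where
$$\nu_i:=\one_{U_{i-1}}(u_i)\,\lambda(u_i)\prod_{j<i:\,u_j\in X'}f_{a_{j-1}}(u_j,u_i).$$
With $f:=f_{a_{i-1}}$, put $\Xi^{\rm out}:=\Xi(\mu^-,f)$ and $\Xi^{\rm in}:=\Xi(\mu^-\cdot f(u_i,\cdot),f)$, the latter being needed only if $u_i\in U_{i-1}$. These quantities are $\mathcal F_{i-1}$-measurable, and \eqref{eq:split} gives $\Xi_{i-1}\ge\Xi^{\rm out}+\nu_i\Xi^{\rm in}$. Restricting to $U_i$ and then applying Lemma~\ref{lem:soft} shows that $\Xi_i\le\Xi^{\rm in}$ if $u_i\in X'$, and that $\Xi_i\le\Xi^{\rm out}$ otherwise.

Let $q_i:=\PP[u_i\in X'\mid\mathcal F_{i-1}]$. We apply the inequality $\ln(A+A')\ge h(q)+(1-q)\ln A+q\ln A'$, valid for all $q\in[0,1]$, with $q=q_i$. Taking expectations and summing over $i$ yields
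\begin{equation}\label{eq:chain}
\E\ln\Xi_0\ge\sum_i\E h(q_i)+\E\sum_{i:\,u_i\in X'}\ln\nu_i+\E\ln\Xi_n.
\end{equation}

To bound the first term, let $\pi_i:=\PP[u_i\in X\mid\mathcal F_{i-1}]\ge q_i$. The chain rule and subadditivity of entropy give
$$\sum_i\E h(\pi_i)=H(X\mid X_0)\ge H(X)-H(X_0)\ge H(X)-n\,h(2\delta p).$$
By Claim~\ref{cl:weights}(a) and Markov's inequality, given $X$ and $X_0$, each vertex lies outside $U_n$ with probability at most $(D+1)\sigma/M\le\delta$. Hence $\sum_i\E(\pi_i-q_i)=\E|X\setminus X'|\le2\delta pn$. Concavity of $h$ gives both $h(\pi_i)\le h(q_i)+h(\pi_i-q_i)$ and $\sum_i\E h(\pi_i-q_i)\le n\,h(2\delta p)$. By \eqref{eq:entropy}, the first term of \eqref{eq:chain} is therefore at least $H(X)-16W/T$.

For the second term, recall that $X$ is independent and that $\lambda\le1$. Using $\ln(1-t)\ge-2t$ for $0\le t\le\frac12$, we find
$$\sum_{i:\,u_i\in X'}\ln\nu_i\ge\sum_{v\in X}\ln\lambda(v)-2\gamma\sum_{\{u,v\}\subseteq X}a_n(N[u]\cap N[v])\ge\sum_{v\in X}\ln\lambda(v)-\gamma D^2a_n(V).$$
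By Claim~\ref{cl:weights}(a), $\gamma D^2\,\E a_n(V)\le\gamma D^2(D+1)W\le W/T$. This proves the claim.
\end{proof}

\begin{claim}\label{cl:new}
$\E\ln\Xi_n\ge(1-4/T)W$.
\end{claim}

\begin{proof}[Proof of the Claim]
Put
$$\beta:=\ln\frac{r}{\gamma\tau}=\ln r+73\ln T\qquad\text{and}\qquad b:=\ln\frac{\delta^2}{2w_*}=\ln\frac{\Delta+1}{2}-10\ln T.$$
Since $p\Delta\ge\frac12$, we have $\beta p\Delta=\ln\Delta-27p\Delta\ln T\le b-1$. Also $b\le T$.

Let $x$ be a vertex with $w_n(x)>0$, so that $x\in B\cap U_n$, and consider the factors $f_{a_{j-1}}(u_j,x)$ in $\mu_n(x)$. Those with $u_j\notin N(x)$ have product at least
$$1-\gamma\sum_{u\in X}a_n(N[u]\cap N[x])\ge1-\gamma D\,a_n(N[x])\ge1-\gamma DM\ge\tfrac12.$$
If $u_j\in X'\cap N(x)$, then $\xi_j=0$ but the weight of $x$ survived step $j$. So $x\notin L_j$, which implies $a_{j-1}(N[u_j]\cap N[x])>\tau$, and the factor is at least $e^{-\beta}$. Finally, each neighbor of $x$ in $X\setminus X'$ multiplies the weight of $x$ by at most $1/\delta\le e^\beta$, and no other vertex increases it. Altogether,
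$$\ln\frac{\mu_n(x)}{w_n(x)}\ge b-\beta\,d_X(x).$$
Apply Lemma~\ref{lem:greedy} to $\mu_n$, $f_{a_n}$ and $w_n$, and average over the process. By Claim~\ref{cl:weights}(a),
$$\E\ln\Xi_n\ge b\,\E|Y|-\beta\,\E\sum_xw_n(x)d_X(x)\ge b\,\E|Y|-\beta p\Delta W.$$
We have $1-f_{a_n}(x,y)\le\one[xy\in E]+\gamma a_n(N[x]\cap N[y])$. So \eqref{eq:initial} and parts (b)--(d) of Claim~\ref{cl:weights} give
$$\E|Y|\ge\E\left[w_n(V)-\sum_xw_n(x)w_n(N[x])-\gamma\sum_za_n(z)w_n(N[z])^2\right]\ge(1-4\sigma)W.$$
Hence $\E\ln\Xi_n\ge(b-4\sigma b-\beta p\Delta)W\ge(1-4/T)W$.
\end{proof}

This completes the proof of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
The function $\ln Z(\lambda)-p\sum_v\ln\lambda(v)$ on $(0,\delta]^V$ tends to infinity as any coordinate tends to $0$, so it has a minimizer $\lambda$. Let $X$ be drawn from the hard-core model with fugacities $\lambda$. The derivative of the function with respect to $\ln\lambda(v)$ is $\PP[v\in X]-p$. Thus $\PP[v\in X]\le p$ for all $v$, with equality outside $B:=\{v:\lambda(v)=\delta\}$. It remains to show that $|B|<n/T$.

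Suppose not. Since $\ln Z(\lambda)=H(X)+\E\sum_{v\in X}\ln\lambda(v)$, Proposition~\ref{prop:augment} gives
\begin{equation}\label{eq:growth}
\ln\Xi(\lambda+\delta^2\one_B,f_0)\ge\ln Z(\lambda)+\frac{n}{4T^3\Delta}.
\end{equation}
On the other hand, $\lambda+\delta^2\one_B\le(1+\delta)\lambda\le2\delta$, and so $e^{\lambda+\delta^2\one_B}-1\le e^{3\delta}\lambda\le2^{5\delta}\lambda$. Splitting independent sets into two parts shows that $Z(2\lambda)\le Z(\lambda)^2$. As $t\mapsto\ln Z(2^t\lambda)$ is convex, it follows that
$$\ln\Xi(\lambda+\delta^2\one_B,f_0)\le\ln Z(2^{5\delta}\lambda)\le(1+5\delta)\ln Z(\lambda).$$
But $\ln Z(\lambda)\le H(X)\le n\,h(p)\le2T^2n/\Delta$. Therefore $5\delta\ln Z(\lambda)\le\frac{10n}{T^4\Delta}<\frac{n}{4T^3\Delta}$, which contradicts \eqref{eq:growth}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:frac}, \ref{thm:ind}, \ref{thm:sharp}, \ref{thm:edges}, \ref{thm:chi}}\label{sec:deduce}

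To obtain Theorem~\ref{thm:frac}, we must remove the exceptional vertices of Theorem~\ref{thm:key}. By linear programming duality, $\chi_f(G)\le1/q$ holds if and only if for every $y:V(G)\to\mathbb R_{>0}$ there is an independent set $I$ with $y(I)\ge q\,y(V(G))$.

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
By enlarging $C$ we may assume that $\Delta$ is large, and since $G$ has no clique on more than $\Delta+1$ vertices we may assume that $r\le\Delta+2$. Put
$$\ell:=\ln\ln\Delta,\qquad R:=(\ln\Delta)^2,\qquad k:=\left\lceil\sqrt{\ln r/\ell}\right\rceil+6,\qquad T:=R^k.$$
Then $k\le\ln\Delta$, and the value of $p$ in Theorem~\ref{thm:key} is $\frac{\ln\Delta}{\Delta(\ln r+200k\ell)}$.

Given positive weights $y$ on $V=V(G)$, split $V$ into the layers $\{v:R^j\le y(v)<R^{j+1}\}$, $j\in\mathbb Z$. Discard the layers in the lightest residue class of $j$ modulo $k$, which loses weight at most $y(V)/k$. The other layers form blocks of $k-1$ consecutive layers. Apply Theorem~\ref{thm:key} to each block independently. Weights within a block differ by a factor of at most $R^{k-1}=T/R$, so its exceptional vertices carry at most a $1/R$ fraction of its weight.

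Take the union of the resulting sets and delete the lighter end of every edge inside it. Such an edge joins different blocks, so the weights of its ends differ by a factor of more than $R$. The expected weight deleted is thus at most $p^2\Delta\,y(V)/R$. As $p\Delta\le\ln\Delta$, we obtain an independent set of expected weight at least
$$\left(1-\frac1k-\frac1R-\frac{p\Delta}{R}\right)p\,y(V)\ge\left(1-\frac3k\right)p\,y(V).$$
Consequently,
$$\chi_f(G)\le\left(1+\frac6k\right)(\ln r+200k\ell)\frac{\Delta}{\ln\Delta}\le\left(\ln r+206\sqrt{\ell\ln r}+2600\ell\right)\frac{\Delta}{\ln\Delta},$$
which is at most the claimed bound for $C\ge103$.
\end{proof}

For the independence number, we first pass to a subgraph whose maximum degree is under control.

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Let $d$ be large and put $k:=d/\ln d$. Choose a non-empty set $S\subseteq V(G)$ maximizing $|S|^2/(2e(S)+k|S|)$, where $e(S)$ counts the edges inside $S$, and let $\Delta:=k+2e(S)/|S|$. Comparing $S$ with $V(G)$ gives $|S|/\Delta\ge n/(d+k)$. If $v\in S$ has $t\ge1$ neighbors in $S$, then comparing $S$ with $S\setminus\{v\}$ gives
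$$\Delta|S|-2t-k\ge\Delta|S|\left(1-\frac1{|S|}\right)^2\ge\Delta|S|-2\Delta.$$
So $G[S]$ has maximum degree at most $\Delta$. Theorem~\ref{thm:key} with $T=\ln\Delta$ now yields
$$\alpha(G)\ge\left(1-\frac1{\ln\Delta}\right)\frac{|S|}{\Delta}\cdot\frac{\ln\Delta}{\ln r+100\ln\ln\Delta}\ge\left(1-\frac1{\ln k}\right)\frac{n}{d+k}\cdot\frac{\ln k}{\ln r+100\ln\ln k}.$$
Here we used that $\Delta\ge k$ and that $x/(\ln r+100\ln x)$ increases for $x\ge e$. Since $k=o(d)$ and $\ln k=(1-o(1))\ln d$, the theorem follows.
\end{proof}

The matching constructions come from the following lower bound on Ramsey numbers.

\begin{theorem}[Brada\v{c}~\cite{bradac}]\label{thm:bradac}
For every $\varepsilon>0$ there is $L$ such that $R(s,t)\ge(t/s)^{(1-\varepsilon)s}$ whenever $s\ge L$ and $t\ge Ls$.
\end{theorem}

Let $\ln\ln N\ll\ln r\ll\ln N$, fix $\eta>0$, and put $s:=\lceil(1+\eta)\ln N/\ln r\rceil$. Then $s\to\infty$ and $\ln(r/s)=(1-o(1))\ln r$, so Theorem~\ref{thm:bradac} gives $R(r,s)=R(s,r)>N$ for large $N$. Hence there are $K_r$-free graphs $G_N$ with
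\begin{equation}\label{eq:ramsey}
|V(G_N)|=N\qquad\text{and}\qquad\alpha(G_N)\le(1+o(1))\frac{\ln N}{\ln r}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The lower bound on $\alpha$ and the upper bound on $\chi_f$ follow from Theorems~\ref{thm:ind} and~\ref{thm:frac}. Both are attained by the graph $G_N$ with $N=\lfloor d\rfloor+1$, which has maximum degree at most $d$ and satisfies $\chi_f(G_N)\ge N/\alpha(G_N)$.
\end{proof}

We turn to the two results on the ordinary chromatic number.

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Put $N:=\sqrt{2m}$ and $s:=\ln N/\ln r$. We must show that the maximum is $(1+o(1))N/s$. The lower bound follows from \eqref{eq:ramsey}, since $G_{\lfloor N\rfloor}$ has at most $m$ edges.

For the upper bound, fix $\varepsilon\in(0,1)$ and remove color classes one at a time. Let $x^2/2$ be the current number of edges, and call a vertex \emph{large} if its current degree exceeds $x$. As long as $x\ge N/\ln^2N$, carry out the first of the following steps that applies.
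\begin{enumerate}
\item[(i)] If there are at least $N^{1-\varepsilon}$ large vertices, remove an independent set of at least $(1-\varepsilon)s$ of them. This exists by the Erd\H{o}s--Szekeres bound $R(r,j+1)\le\binom{r+j-1}{j}\le r^j$.
\item[(ii)] If the maximum degree is at most $(1+\varepsilon)x$, remove an independent set with degree sum at least $(1-\varepsilon)sx$. This exists because the degrees sum to $x^2$ and, by Theorem~\ref{thm:frac}, $\chi_f\le(1+\varepsilon+o(1))x/s$.
\item[(iii)] Otherwise, give each large vertex its own color and remove it.
\end{enumerate}
Steps (i) and (ii) remove at least $(1-\varepsilon)sx$ edges and so decrease $x$ by at least $(1-\varepsilon)s$. They therefore use at most $N/((1-\varepsilon)s)$ colors in total. From one step (iii) to the next, $x$ drops by a factor of at least $1+\varepsilon$, so these steps use $O(N^{1-\varepsilon}\ln\ln N)$ colors. The final graph has chromatic number at most $x+1=o(N/s)$. As $\varepsilon$ was arbitrary, we are done.
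\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
We may assume that $n\ge2$ and $r\le\Delta$. Put $s:=\ln\Delta/\ln r$, fix $\varepsilon\in(0,\frac14)$, and let $Q:=\lceil3\varepsilon^{-4}\ln n\rceil=\Delta^{o(1)}$. We color in rounds. Suppose that the uncolored graph has maximum degree at most $x$, where $\Delta/\ln^2\Delta\le x\le\Delta$.

By the Chernoff bound and a union bound, its vertices can be split into $Q$ parts so that every vertex has at most $x':=(1+\varepsilon)x/Q=\Delta^{1-o(1)}$ neighbors in each part. By Theorem~\ref{thm:frac}, each part has a random independent set containing each of its vertices with probability at least $q:=s/((1+\varepsilon)x')=o(1)$. Draw $\lceil\varepsilon/q\rceil$ such sets from each part, all independently, and use them as new color classes. This takes at most $(1+\varepsilon)^3\varepsilon x/s$ colors.

The number of neighbors of a given vertex that remain uncolored is a sum of $Q$ independent random variables in $[0,x']$, and its mean is at most $e^{-\varepsilon}x$. By Hoeffding's inequality, it exceeds its mean by more than $\varepsilon^2x$ with probability at most $e^{-\varepsilon^4Q/2}<1/n$. So some outcome leaves an uncolored graph of maximum degree at most $(1-\varepsilon+2\varepsilon^2)x$.

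Repeat this until $x<\Delta/\ln^2\Delta$, and finish greedily with $o(\Delta/s)$ further colors. Summing the geometric series, we use at most
$$\left(\frac{(1+\varepsilon)^3}{1-2\varepsilon}+o(1)\right)\frac\Delta s$$
colors in total. Letting $\varepsilon\to0$ proves the theorem.
\end{proof}

\end{document}
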